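\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\op}{\operatorname}
\renewcommand{\epsilon}{\varepsilon}

\title{Symplectic ball packings of concave toric domains\\ and of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
ECH capacities decide whether a union of balls embeds symplectically into a four-dimensional convex toric domain. We show that they fail to decide this for every smooth concave toric domain other than an ellipsoid. In particular they fail for strictly convex bodies arbitrarily close to the round ball. The cause is a new obstruction: a ball of maximal size, however it is embedded, cuts the domain in two, and every other ball has to choose a side. We use it to solve a large class of packing problems completely. As consequences, the set of ball sizes that pack a convex body need not be convex, the space of packings can have exponentially many components, and four-dimensional symplectic ball packing is NP-hard.
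\end{abstract}

\section{Introduction}

\subsection{The main theorem}

For a region $\Omega$ in the first quadrant, let $X_\Omega\subset\C^2$ be its preimage under the map
\[
(z_1,z_2)\mapsto(x,y)=(\pi|z_1|^2,\pi|z_2|^2).
\]
The region $\Omega$ and the toric domain $X_\Omega$ are called \emph{concave} if $\Omega$ is the compact region under the graph of a convex decreasing function which runs from the $y$-axis to the $x$-axis. They are called \emph{convex} if $\Omega$ is a convex region bounded by the axes and a curve joining them. The triangle $\Delta(a)=\{x+y\le a\}$ gives the ball $B(a)$.

Hutchings \cite{qech} defined the ECH capacities $c_k$, $k\ge0$, which are monotone under symplectic embeddings in dimension four. Cristofaro-Gardiner \cite{cg} proved that they are a complete obstruction to embedding a concave toric domain into a convex one, and that such embeddings are unique up to isotopy. Two extensions suggest themselves. One is to let the target be any convex body in $\R^4$. The other is to let the target be concave and the domain be a union of balls; here sharpness was proved for certain targets in \cite{concave}. In this paper we show that both extensions are false, and we identify the obstruction that ECH capacities miss.

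Say that a finite list $\mathbf a=(a_j)$ of positive numbers \emph{packs} $X$ if $\coprod_jB(\lambda a_j)$ embeds symplectically into $\op{int}(X)$ for every $\lambda<1$. Write $c_k(\mathbf a)=c_k(\coprod_jB(a_j))$, and write $\mathbf a_I$ for the sublist indexed by a set $I$. We say that ECH capacities are \emph{sharp for ball packings of $X$} if every list with $c_k(\mathbf a)\le c_k(X)$ for all $k$ packs $X$.

Let $\Omega$ be concave, and let $w$ be the largest number with $\Delta(w)\subset\Omega$. Removing $\Delta(w)$ leaves a piece next to the $y$-axis and a piece next to the $x$-axis. After integral affine changes of coordinates these are concave regions $\Omega^-$ and $\Omega^+$, possibly empty; see \S\ref{sec:weights}. The complement of the standard ball $B(w)$ thus falls into two parts. Our main theorem says that this is felt by every embedding of a maximal ball.

\begin{theorem}\label{thm:main}
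Let $\Omega$ be concave, with $w$ and $\Omega^\pm$ as above. If $(w,a_1,\ldots,a_r)$ packs $X_\Omega$, then there is a partition $\{1,\ldots,r\}=I^-\sqcup I^+$ such that
\[
c_k(\mathbf a_{I^-})\le c_k(X_{\Omega^-})\quad\text{and}\quad c_k(\mathbf a_{I^+})\le c_k(X_{\Omega^+})\qquad\text{for all }k.
\]
If $\Omega^-$ and $\Omega^+$ are triangles, the converse also holds.
\end{theorem}

\begin{example}\label{ex:first}
Let the upper boundary of $\Omega$ have vertices $(0,4)$, $(1,2)$, $(2,1)$, $(4,0)$. Then $w=3$ and $\Omega^\pm=\Delta(1)$. By Theorem~\ref{thm:main}, the list $(3,s,s,s)$ packs $X_\Omega$ if and only if $s\le1/2$. ECH capacities give only $s\le2/3$, because they do not distinguish $B(1)\sqcup B(1)$ from the ellipsoid $E(1,2)$.
\end{example}

Repeating the decomposition of $\Omega$ in each piece produces the weight sequence of $\Omega$. Say that $\Omega$ \emph{branches} if at some stage both pieces are nonempty.

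\begin{theorem}\label{thm:notsharp}
If a concave region $\Omega$ branches, then ECH capacities are not sharp for ball packings of $X_\Omega$. If the upper boundary of $\Omega$ is $C^1$, then they are sharp for ball packings of $X_\Omega$ if and only if $X_\Omega$ is an ellipsoid.
\end{theorem}

This applies for instance to the Lagrangian bidisk, a convex body whose interior Ramos \cite{ramos} identified with that of a concave toric domain with curved boundary.

The obstruction persists when the large ball is not maximal, and in a definite range it gives the complete answer. Let
\begin{equation}\label{eqn:support}
\ell_\Omega(p,q)=\inf\{px+qy\mid x,y\ge0,\ (x,y)\notin\Omega\}.
\end{equation}

\begin{theorem}\label{thm:exact}
Let $\Omega$ be concave with $w$ as above, and suppose that $\Omega\subset\Delta(w+\delta)$, where $0<\delta<w$. Let $a_0=w-\delta$ and $a_1+\cdots+a_r\le a_0$. Then $(a_0,a_1,\ldots,a_r)$ packs $X_\Omega$ if and only if there is a partition $\{1,\ldots,r\}=I^-\sqcup I^+$ such that every set $S$ of $k\ge1$ indices satisfies
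\begin{equation}\label{eqn:criterion}
ka_0+\sum_{j\in S}a_j\le
\begin{cases}
\ell_\Omega(k+1,k)&\text{if }S\subset I^-,\\
\ell_\Omega(k,k+1)&\text{if }S\subset I^+.
\end{cases}
\end{equation}
\end{theorem}

\subsection{Convex bodies and computational complexity}

One might hope to restore sharpness by finding better capacities. Each ECH inequality for a ball packing is a family of inequalities $\sum m_ja_j\le\op{const}$. Any collection of obstructions of this form, together with the volume constraint, cuts out a convex set of lists. The next theorem shows that no such collection can be sharp, even near the round ball.

\begin{theorem}\label{thm:convexbodies}
For a large integer $m$ let $\sigma_m=\frac{125}{729(m+1/2)}$ and
\[
X_m=\big\{z\in B(2)\ \big|\ \pi|z|^2\le1+\sigma_m(\pi|z_1|^2-\pi|z_2|^2)^4\big\}.
\]
These are smooth strictly convex bodies which converge to $B(1)$ in $C^\infty$.
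\begin{itemize}
\item[(a)] The set of lists in $\R_{>0}^{2m+2}$ which pack $X_m$ is not convex.
\item[(b)] It is NP-hard to decide, given $m$ and a list of rational numbers, whether the list packs $X_m$.
\end{itemize}
\end{theorem}

Failure of sharpness for $X$ is inherited by every $X'$ with $\lambda X\subset X'\subset\lambda^{-1}X$, for $\lambda$ close to $1$, as one sees by shrinking the balls slightly. So it occurs on open sets of convex bodies arbitrarily near the ball.

For polygonal targets, the classical bin packing problem is a special case of symplectic ball packing.

\begin{theorem}\label{thm:np}
Deciding whether a list of rational numbers packs $X_\Omega$, for a given concave lattice polygon $\Omega$, is NP-hard in the strong sense. It is NP-hard already for the single polygon whose upper boundary has vertices $(0,6)$, $(1,4)$, $(2,3)$, $(5,1)$, $(7,0)$.
\end{theorem}

\begin{remark}
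We do not solve the ball packing problem for concave toric domains in general: our criteria require one ball to be large. By Theorem~\ref{thm:np}, a general criterion cannot be checkable in polynomial time unless $\mathrm P=\mathrm{NP}$.
\end{remark}

\subsection{Idea of the proof and relationship with previous work}

The shortest Reeb orbits on the boundary of a concave toric domain form a circle's worth of Hopf fibres, of action $w$. Each bounds a holomorphic plane through the centre of the large ball. These planes have too little area to reach the centre of any other ball, so after blowing up they sweep out a hypersurface which divides the other balls into two groups. We have no control over the shape of this hypersurface, or even over the volume on either side of it. We therefore discard one side and glue in a long thin tube in its place. By the Gromov--McDuff theorem the result is again a toric domain, and its ECH capacities give the new obstruction.

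Separating by a family of holomorphic discs is the idea of Eliashberg's proof of the camel theorem; see \cite{mt}. Families of planes asymptotic to Hopf orbits go back to Hofer, Wysocki and Zehnder \cite{hwz}. Our use of the Gromov--McDuff theorem after a surgery follows \cite{cg}, and the packings that we construct are toric packings of the kind used in \cite{concave}.

For \emph{connected} domains, non-sharpness for concave targets can be seen more cheaply: two concave domains with the same weights can have different Gutt--Hutchings capacities \cite{gh}. For ball packings of concave toric domains we know of no earlier obstruction beyond ECH capacities. Leipold and Vallentin \cite{lv} showed that computing the Ekeland--Hofer--Zehnder capacity of a polytope is NP-hard. In their result the dimension is part of the input, whereas here it is four.

\subsection{Connectivity of the space of embeddings}

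The side on which a ball lies is an isotopy invariant. This gives the following contrast with the uniqueness theorem of \cite{cg}. It applies in particular to the convex bodies $X_m$.

\begin{proposition}\label{prop:components}
Let $\Omega$ be concave and symmetric under $(x,y)\mapsto(y,x)$, and suppose that $X_\Omega$ is not a ball. For every $r$ there are $r+1$ closed balls such that the space of symplectic embeddings of their disjoint union into $\op{int}(X_\Omega)$ has at least $2^r$ path components.
\end{proposition}

\section{Weight sequences and legs}\label{sec:weights}

\subsection{Legs}

Let $\Omega$ be the concave region under the graph of $f$, and let $w=\ell_\Omega(1,1)$. Choose a point $(x_*,y_*)$ of the graph with $x_*+y_*=w$. Define a convex nonincreasing function on $[0,\infty)$ by
\[
h(v)=f(v)+v-w\quad(v\le x_*),\qquad h(v)=0\quad(v\ge x_*).
\]
The piece $\Omega^-$ is the closure of $\{(u,v)\mid v\ge0,\ 0\le u<h(v)\}$. For $0<\delta<w$, the \emph{leg} of width $\delta$ is the unbounded region
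\[
\Omega^-_\delta=\{(u,v)\mid v\ge0,\ 0\le u\le\delta+h(v)\}.
\]
With $a_0=w-\delta$, the coordinates are
\begin{equation}\label{eqn:uv}
u=x+y-a_0,\qquad v=x.
\end{equation}
So the leg is the part of $\Omega\setminus\Delta(a_0)$ to the left of $x_*$, continued by an infinite strip. Define $\Omega^+$ and $\Omega^+_\delta$ by exchanging $x$ and $y$. Formula \eqref{eqn:support} makes sense for all of these regions, with $\ell_\emptyset=0$, and for $p,q>0$ it gives
\begin{equation}\label{eqn:legsupport}
\ell_{\Omega^-_\delta}(p,q)=\ell_\Omega(p+q,p)-pa_0,\qquad
\ell_{\Omega^+_\delta}(p,q)=\ell_\Omega(p,p+q)-pa_0.
\end{equation}
The same formulas with $a_0=w$ hold for $\Omega^\pm$. The function $\ell_\Omega$ is concave and homogeneous of degree one, hence superadditive.

The \emph{weights} $w_i$ of $\Omega$ are $w$ together with the weights of $\Omega^-$ and $\Omega^+$. They satisfy $\sum w_i^2=2\op{area}(\Omega)$ and $\sum w_i<\infty$; see \cite[\S3.1]{ruelle}.

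\subsection{Facts about ECH capacities}

Besides monotonicity and scaling, we use the following.

\begin{itemize}
\item[(F1)] \cite{qech} We have $c_k(X\sqcup X')=\max_{i+j=k}(c_i(X)+c_j(X'))$, and
\[
c_k(\mathbf a)=\sup\Big\{\sum d_ja_j\ \Big|\ d_j\in\Z_{\ge0},\ \sum d_j(d_j+1)\le2k\Big\}.
\]
\item[(F2)] \cite[Thm.~1.4]{concave} If $\Omega$ is concave with weights $w_i$, then $c_k(X_\Omega)=c_k(\coprod B(w_i))$. In particular $c_1(X_\Omega)=w$.
\item[(F3)] \cite[Thm.~1.21]{concave} If $\Omega$ is concave, then $c_k(X_\Omega)$ is the maximum of $\sum_i\ell_\Omega(p_i,q_i)$ over the concave lattice polygons which contain exactly $k$ lattice points not on their upper boundary. Here $(q_i,-p_i)$, with $p_i,q_i>0$, are the edges of the upper boundary.
\item[(F4)] (Traynor's trick, \cite[Lem.~1.8]{concave}) If $\Omega$ contains triangles with disjoint interiors which are integral affine equivalent to $\Delta(a_j)$, then $(a_j)$ packs $X_\Omega$, with each ball lying over the interior of its triangle.
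\item[(F5)] \cite{cg} ECH capacities are sharp for ball packings of convex toric domains. (Apply the main theorem of \cite{cg} to a concave domain with the given weights, and use (F2) and (F4).)
\end{itemize}

\subsection{The key theorem}

All of our obstructions come from the following result, proved in \S\ref{sec:planes} and \S\ref{sec:cutting}.

\begin{theorem}\label{thm:key}
Let $\Omega$ be concave and $a_0=w-\delta$ with $0<\delta<w$. Suppose that $\coprod_{j=0}^rB(a_j)$ embeds symplectically into $\op{int}(X_\Omega)$, and that $a_j>\delta$ for all $j\ge1$. Then there is a partition $\{1,\ldots,r\}=I^-\sqcup I^+$ and there are symplectic embeddings
\[
\coprod_{j\in I^-}B(a_j)\to X_{\Omega^-_\delta},\qquad\coprod_{j\in I^+}B(a_j)\to X_{\Omega^+_\delta}.
\]
\end{theorem}

\section{Holomorphic planes through a point}\label{sec:planes}

\subsection{Preliminaries}

Call a concave region \emph{regular} if $f$ is smooth, $f'<0$, $f''>0$, and $(x_*,y_*)$ is not on an axis. For any concave $\Omega$ and $\epsilon>0$ there is a regular $\Omega'$ with $\Omega\subset\Omega'\subset(1+\epsilon)\Omega$.

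In this section $\Omega$ is regular, $X=X_\Omega$, and $Y=\partial X$ carries the standard contact form $\lambda_0$. The Reeb orbits are described in \cite[\S3]{concave}. The two circles on the coordinate axes are orbits, with actions equal to the intercepts of $\Omega$. All other orbits lie on tori over points of slope $-p/q$, and have action $\ell_\Omega(p,q)$ for positive integers $p,q$. Hence the orbits of action at most $w$ are exactly the Hopf circles in the torus $T$ over $(x_*,y_*)$.

These circles form a Morse--Bott family $\Gamma\cong S^1$. Each has action $w$ and self-linking number $-1$, and any two link once. Because $f''>0$, the two orbits obtained by perturbing this family have Conley--Zehnder indices $3$ and $4$ in the global trivialization of the contact structure.

Identify $\C^2\setminus\op{int}(X)$ with $[0,\infty)\times Y$, with symplectic form $d(e^\rho\lambda_0)$. Let $\mathcal J$ be the contractible space of compatible almost complex structures on $\C^2$ which are cylindrical on this end. A \emph{plane} will mean a finite energy $J$-holomorphic plane asymptotic to some $\gamma\in\Gamma$. By Stokes' theorem, the part of a plane inside $X$ has area at most $w$.

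We use SFT compactness \cite{behwz}, the exponential convergence of planes to their asymptotic orbits \cite{hwz4}, and the following case of Wendl's automatic transversality theorem \cite[Thm.~1 and \S2]{wendl}.

Consider an embedded plane, with its asymptotic orbit either fixed or free to move in $\Gamma$. Let $\op{CZ}$ be the corresponding index at the puncture. The Fredholm index is $\op{ind}=\op{CZ}-1$. The normal first Chern number is given by $2c_N=\op{ind}-2+e$, where $e=1$ if $\op{CZ}$ is even and $e=0$ otherwise. If $\op{ind}>c_N$, then the plane is Fredholm regular. Moreover, the zeros of a nontrivial infinitesimal normal deformation have positive orders, which add up to at most $c_N$. In our situation the values are
\begin{equation}\label{eqn:indices}
\begin{array}{lccc}
&\op{CZ}&\op{ind}&c_N\\
\text{fixed orbit}&3&2&0\\
\text{free orbit}&4&3&1
\end{array}
\end{equation}

\subsection{A circle of planes}

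\begin{lemma}\label{lem:planes}
For $J\in\mathcal J$, $p\in\op{int}(X)$ and $\gamma\in\Gamma$, one can choose an embedded plane $P_\gamma=P_\gamma(J,p)$ through $p$ and asymptotic to $\gamma$, continuously in $(J,p,\gamma)$ and smoothly in $\gamma$, such that:
\begin{itemize}
\item[(a)] if $\gamma\ne\gamma'$, then $P_\gamma$ and $P_{\gamma'}$ meet only at $p$, and transversally;
\item[(b)] the normal component of $\partial P_\gamma/\partial\gamma$ has a simple zero at $p$ and no other zero;
\item[(c)] if $J=i$ near $0$ and the complex lines $\C\gamma$, $\gamma\in\Gamma$, are $J$-holomorphic, then $P_\gamma(J,0)=\C\gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
A plane is asymptotic to a simple orbit, so it is somewhere injective and its end has writhe zero. In the global trivialization, the relative adjunction formula \cite[\S3.3]{lectures} reads $0=1-1-2s$, where $s$ is the count of singularities. So every plane is embedded.

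Let $\mathcal M$ be the space of tuples $(J,p,\gamma,P)$, where $P$ is a $J$-holomorphic plane through $p$ asymptotic to $\gamma$. We claim that
\[
\mathcal M\to\mathcal J\times\op{int}(X)\times\Gamma
\]
is a covering map.

By the first row of \eqref{eqn:indices}, the planes asymptotic to a fixed $\gamma$ are regular. They have a two-dimensional space of normal deformations, and a nonzero deformation vanishes nowhere. The point constraint is therefore transverse, and the map is a local homeomorphism.

For properness, consider the limit building of a sequence of planes whose parameters converge. It has no closed components, by exactness. At each level the total action is at most $w$, so there is exactly one orbit there, of action $w$. Every symplectization level then has zero $d\lambda_0$-energy and is a trivial cylinder. So the limit is again a plane, and the claim follows.

On the end, the lines $\C\gamma$ are trivial cylinders. Hence the set of $J$ as in (c) is nonempty and connected. For one such $J$, the lines give a section of the covering over $\{J\}\times\{0\}\times\Gamma$. Since $\mathcal J\times\op{int}(X)$ is contractible, this extends uniquely to a global section, and the section satisfies (c).

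Planes with different asymptotic orbits have intersection number equal to the linking number of the orbits, which is $1$. Positivity of intersections gives (a).

Finally, $\partial P_\gamma/\partial\gamma$ is a normal deformation with free orbit. It is nontrivial because the orbit moves, and it vanishes at $p$. By the second row of \eqref{eqn:indices} this zero is simple and is the only one.
\end{proof}

Now suppose that $\coprod_{j=0}^rB(a_j)$ is embedded in $\op{int}(X)$, with centres $p_j$. Call $J\in\mathcal J$ \emph{adapted} if it is the push-forward of $i$ on these balls. For adapted $J$, a plane through $p_j$ has area at least $a_j$ in the $j$th ball, by the monotonicity lemma. Therefore
\begin{equation}\label{eqn:miss}
a_0+a_j>w\quad\Longrightarrow\quad p_j\notin P_\gamma(J,p_0)\ \text{ for all }\gamma\in\Gamma.
\end{equation}

\section{Cutting along the planes}\label{sec:cutting}

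\subsection{Proof of the key theorem}

We need the Gromov--McDuff theorem \cite[Thm.~9.4.2]{ms} in the following form. Let $N$ be a connected symplectic four-manifold with $H_2(N)=0$, and let $Z\subset N$ be compact. Suppose that $N\setminus Z$ is identified symplectically with the complement of a compact star-shaped set in $\R^4$. Then $N$ is symplectomorphic to $\R^4$, by a map which agrees with this identification outside any prescribed neighbourhood of $Z$.

\begin{proof}[Proof of Theorem~\ref{thm:key}]
\emph{Step 1. Approximation.} Suppose that $\Omega\subset\Omega'\subset(1+\epsilon)\Omega$, and form the legs of $\Omega'$ with the same $a_0$. By \eqref{eqn:legsupport} and the bounds $\ell_\Omega(p+q,p),\ell_\Omega(p,p+q)\ge pw$, they are contained in $(1+\epsilon w/\delta)\Omega^\pm_\delta$.

The given embedding extends to slightly larger balls, so it is enough to prove the conclusion with targets enlarged by a factor arbitrarily close to $1$. We may therefore enlarge $\Omega$ slightly whenever convenient, keeping the strict inequalities $a_0+a_j>w$. In particular we assume that $\Omega$ is regular.

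\emph{Step 2. The hypersurface.} Choose $J$ adapted to slightly larger balls, and let $P_\gamma=P_\gamma(J,p_0)$. We first make these planes standard near the boundary.

For large $\rho$, the plane $P_\gamma$ is a graph over the trivial cylinder on $\gamma$. The graphing function and its first derivatives, including the derivative in $\gamma$, decay exponentially in $\rho$. Cut it off on an interval $[\rho_0,\rho_0+1]$, so that $P_\gamma$ equals the trivial cylinder for $\rho\ge\rho_0+1$. For large $\rho_0$ this preserves properties (a) and (b) of Lemma~\ref{lem:planes}.

Fix a small $\epsilon>0$. Choose $\varphi:[0,\rho_0+2]\to[0,4\epsilon]$ with $\varphi'>0$, with $\varphi(\rho)=\rho$ near $0$, and with $\varphi'=\epsilon$ on $[\rho_0,\rho_0+2]$. Give the set $\{\rho\le\rho_0+2\}$ the symplectic form $d(e^{\varphi(\rho)}\lambda_0)$ outside $X$. This form is compatible with $J$. On $[\rho_0,\rho_0+2]\times Y$ it is a positive multiple of $\epsilon\,d\rho\wedge\lambda_0+d\lambda_0$. So the modified planes are symplectic if $\rho_0$ is large compared with $\epsilon$.

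The map $\rho\mapsto\varphi(\rho)$ identifies this manifold with a slight dilation of $X$, which we rename $X$. We now have a circle of embedded symplectic discs $P_\gamma\subset X$ of area $w$. They agree with the lines $\C\gamma$ near $\partial X$, they satisfy (a) and (b), and by \eqref{eqn:miss} they miss $p_1,\ldots,p_r$.

Let $\widetilde X$ be the complex blowup of $X$ at $p_0,\ldots,p_r$. As in \cite{mp}, give it a symplectic form which is unchanged outside the larger balls, is K\"ahler inside them, and gives the exceptional sphere $E_j$ area $a_j$. The proper transforms of the $P_\gamma$ are symplectic discs of area $w-a_0=\delta$. Each meets $E_0$ once, transversally, and misses the other $E_j$. By (a) they are disjoint. By (b) their normal variation in $\gamma$ vanishes nowhere, even on $E_0$. Their union is therefore an embedded solid torus $V\subset\widetilde X$ with $\partial V=T$.

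\emph{Step 3. The two sides.} Since $\widetilde X$ is simply connected, $V$ divides it into two compact pieces $W^-$ and $W^+$. Let $W^-$ be the one containing the part of $\partial X$ where $x\le x_*$. Let $I^\pm$ be the set of $j\ge1$ with $E_j\subset W^\pm$.

The Mayer--Vietoris sequence gives
\[
0\to H_2(W^-)\oplus H_2(W^+)\to H_2(\widetilde X)\to H_1(V)=\Z.
\]
The last map sends $E_0$ to a generator and the other $E_j$ to zero. Hence
\begin{equation}\label{eqn:h2}
H_2(W^-)=\bigoplus_{j\in I^-}\Z E_j.
\end{equation}
From now on we treat $W^-$; the other side is symmetric.

\emph{Step 4. Attaching a tube.} Let $\theta_1,\theta_2\in\R/\Z$ be the angles on $\C^2$, and put $\alpha=\theta_2$ and $\beta=\theta_1-\theta_2$. In the coordinates \eqref{eqn:uv} the symplectic form is $du\wedge d\alpha+dv\wedge d\beta$, and the $\beta$-circles collapse where $v=0$. So a neighbourhood of $W^-\cap\partial X$ is identified with a subset of a new copy of $\C^2$, with moment map $(u,v)$. Under this identification $W^-\cap\partial X$ is the part of $\partial X_{\Omega_\delta^-}$ where $v\le x_*$. Near $T$, the hypersurface $V$ is given by
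\[
v=F(u):=\frac{x_*}{w}(u+a_0),\qquad u\le\delta,
\]
and its discs are the sets $\beta=\op{const}$.

Let $(D,\omega_D)$ be the standard disc of area $\delta$, with polar coordinates $(u,\alpha)$. The group of compactly supported diffeomorphisms of a disc is connected. Together with Moser's argument, this shows that the coordinates $(u,\alpha,\beta)$ near $T$ extend to a trivialization $V\cong D\times S^1$ which is symplectic on each disc. The restriction of the symplectic form to $V$ is closed, so it equals
\[
\omega_D+dH\wedge d\beta
\]
for a function $H:D\times S^1\to\R$. We can take $H=F(u)$ near $\partial D\times S^1$.

Thus $V$, with its two-form, is isomorphic to the graph $\{v=H\}$ in the symplectic manifold $(D\times S^1\times\R,\ \omega_D+dv\wedge d\beta)$. Choose $K>\max H$. By the neighbourhood theorem for hypersurfaces, applied relative to the toric identification near $T$, we can glue along $V$ to obtain a compact symplectic manifold
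\[
Z=W^-\cup_V\{H\le v\le K\}.
\]

Let $\Omega_K=\Omega^-_\delta\cap\{v\le K\}$. The boundary of $Z$ consists of $W^-\cap\partial X$, the side $\{u=\delta,\ x_*\le v\le K\}$, and the top $\{v=K\}$. A neighbourhood of it is therefore identified symplectically with a neighbourhood of the boundary in $X_{\Omega_K}$.

\emph{Step 5. Recognizing the result.} Blow down the spheres $E_j\subset Z$, $j\in I^-$. This produces disjoint embedded balls $B(a_j)$ in the interior. Then attach $\C^2\setminus X_{\Omega_K}$ along the boundary, and call the result $N$. By \eqref{eqn:h2} we have $H_2(N)=0$.

The set $X_{\Omega_K}$ is star-shaped, because $h$ is nonincreasing. By the Gromov--McDuff theorem, the balls $B(a_j)$, $j\in I^-$, embed disjointly into $X_{\lambda\Omega_K}$ for every $\lambda>1$. By Step 1 this proves the theorem.
\end{proof}

\subsection{Proof of the main theorem}

Passing to the limit $\delta\to0$ leaves long thin legs, which ECH capacities do not see. The next definition allows for them, so that the argument can be iterated.

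\begin{definition}
Let $\Omega$ be concave or empty. A list $\mathbf a$ \emph{fits} $\Omega$ if there are concave regions $\Omega_n$ such that $\coprod B(a_j)$ embeds into $\op{int}(X_{\Omega_n})$ for each $n$, and
\[
\limsup_{n\to\infty}\ell_{\Omega_n}(p,q)\le\ell_\Omega(p,q)\qquad\text{for all integers }p,q>0.
\]
\end{definition}

A list which packs $X_\Omega$ fits $\Omega$. The maximum in (F3) is over a finite set, so a list which fits $\Omega$ satisfies $c_k(\mathbf a)\le c_k(X_\Omega)$ for all $k$. In particular, only the empty list fits $\emptyset$.

\begin{proposition}\label{prop:split}
Let $\Omega$ be concave and $w=\ell_\Omega(1,1)$. If $(w,a_1,\ldots,a_r)$ fits $\Omega$, then there is a partition such that $\mathbf a_{I^-}$ fits $\Omega^-$ and $\mathbf a_{I^+}$ fits $\Omega^+$.
\end{proposition}

\begin{proof}
Let $\Omega_n$ be as in the definition, and put $\delta_n=\ell_{\Omega_n}(1,1)-w$. Since $B(w)$ embeds into the interior of $X_{\Omega_n}$, (F2) gives $\delta_n>0$, and so $\delta_n\to0$. For large $n$ we can apply Theorem~\ref{thm:key} to $\Omega_n$ with $a_0=w$. Pass to a subsequence on which the partition is constant.

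The balls indexed by $I^\pm$ then lie over a compact subset of the leg $(\Omega_n)^\pm_{\delta_n}$. Hence they lie in the interior of a bounded concave toric domain whose region is contained in $(1+1/n)(\Omega_n)^\pm_{\delta_n}$. By \eqref{eqn:legsupport}, these regions satisfy the required bound with respect to $\Omega^\pm$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first statement follows from Proposition~\ref{prop:split}. Conversely, if $\Omega^\pm$ are triangles, then $\mathbf a_{I^\pm}$ packs the ellipsoid $X_{\Omega^\pm}$ by (F5). The coordinates of Step 4, with $a_0=w$, identify the parts of these two ellipsoids where $u>0$ with disjoint subsets of $X_\Omega\setminus B(w)$. Any smaller ellipsoid embeds into the part where $u>0$, by the construction behind (F4): use an area preserving embedding of the disc into a punctured disc which increases $u$ arbitrarily little. So $(w,a_1,\ldots,a_r)$ packs $X_\Omega$.
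\end{proof}

\subsection{Packings with one large ball}\label{sec:fans}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
\emph{Step 1. Capacities of a leg.} We claim that if $\Omega\subset\Delta(w+\delta)$, then every concave region $\Omega'\subset\Omega^-_\delta$ satisfies
\begin{equation}\label{eqn:legcapacity}
c_k(X_{\Omega'})\le\ell_{\Omega^-_\delta}(k,1)=\ell_\Omega(k+1,k)-ka_0.
\end{equation}
Let $(u_*,v_*)$ be a point on the outer boundary of the leg which minimizes $ku+v$. Then $u_*\ge\delta$. By hypothesis, the leg meets the $u$-axis in a subset of $[0,2\delta]$.

Take a polygon as in (F3) and cut it into columns of width one. Let $p_1\ge p_2\ge\cdots$ be the amounts by which its upper boundary drops across these columns, and let $p'=p_2+p_3+\cdots$. Counting lattice points on the lines $u=0$ and $u=1$ gives $k\ge(p_1+p')+p'$. The sum in (F3) equals $\sum_i\ell_{\Omega'}(p_i,1)$. Estimate the first term at $(u_*,v_*)$ and the others at $(2\delta,0)$. This gives
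\[
\sum_i\ell_{\Omega'}(p_i,1)\le p_1u_*+v_*+2\delta p'\le ku_*+v_*,
\]
which is \eqref{eqn:legcapacity}.

\emph{Step 2. Necessity.} Suppose that the list packs $X_\Omega$, and first discard the balls with $j\ge1$ and $a_j\le\delta$. For $\lambda<1$ close to $1$, Theorem~\ref{thm:key} applies to the balls $B(\lambda a_j)$, with $\delta$ replaced by the larger number $w-\lambda a_0$. Choose a sequence $\lambda\to1$ along which the partition is constant.

If $S\subset I^-$ has $k$ elements, then $\sum_Sa_j\le c_k(\mathbf a_S)$ by (F1). So monotonicity and \eqref{eqn:legcapacity} give \eqref{eqn:criterion} in the limit. The same argument applies to $I^+$.

Now add the discarded indices to $I^-$. This preserves \eqref{eqn:criterion}, because $a_0+a_j\le w$ for these indices, while $\ell_\Omega(k+2,k+1)\ge\ell_\Omega(k+1,k)+w$ for $k\ge0$.

\emph{Step 3. Sufficiency.} Let $b_1\ge b_2\ge\cdots$ be the sizes indexed by $I^-$, and let $s_j=b_1+\cdots+b_j$. In the coordinates \eqref{eqn:uv}, let $\Delta_j$ be the triangle with vertices
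\[
(0,s_{j-1}),\qquad(0,s_j),\qquad(b_j,\,s_j-jb_j).
\]
It is integral affine equivalent to $\Delta(b_j)$. It lies in $\{u\ge0,\ 0\le v\le s_j\}$, and hence in the first quadrant of the $(x,y)$-plane, outside the interior of $\Delta(a_0)$.

The triangle $\Delta_j$ lies in $\{ju+v\le s_j\}$, and in $\{iu+v\ge s_i\}$ for $i<j$. So the triangles have disjoint interiors. The inequality $ju+v\le s_j$ reads $(j+1)x+jy\le ja_0+s_j$, so \eqref{eqn:criterion} gives $\Delta_j\subset\Omega$.

Construct triangles for $I^+$ in the same way, with $x$ and $y$ exchanged. An interior point common to the two families would satisfy $a_0<x+y<a_1+\cdots+a_r$, which is impossible. Now apply (F4).
\end{proof}

\subsection{Connectivity}

\begin{proof}[Proof of Proposition~\ref{prop:components}]
Both intercepts of $\Omega$ exceed $w$, so $\eta=\ell_\Omega(2,1)-w$ is positive. By superadditivity $\ell_\Omega(k+1,k)\ge kw+\eta$ for $k\ge1$. Choose $\delta>0$ with $2r\delta\le\eta$ and $3r\delta<a_0/2$, where $a_0=w-\delta$.

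For any partition $I^-\sqcup I^+$, Step 3 of \S\ref{sec:fans} gives $r$ triangles of size $3\delta$ in $\Omega\setminus\op{int}\Delta(a_0)$. Those indexed by $I^-$ lie in $\{x<y\}$, and the others lie in $\{x>y\}$. Embed a closed ball $B(2\delta)$ over the interior of each triangle, and embed $B(a_0)$ by inclusion. We claim that these $2^r$ embeddings are pairwise non-isotopic. It is enough to show this after enlarging $\Omega$ to a symmetric regular region with $w<a_0+2\delta$.

Given any embedding of these balls and an adapted $J$, the planes $P_\gamma(J,p_0)$ form a proper three-dimensional cycle in $\C^2$. By \eqref{eqn:miss} it avoids $p_1,\ldots,p_r$. Consider its mod $2$ intersection number with a path which starts at $p_j$ and goes to infinity along the $z_2$-axis. Adapted structures form a connected set and can be chosen continuously along an isotopy, so this number is an isotopy invariant.

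For the embeddings above we can choose $J$ as in Lemma~\ref{lem:planes}(c). The cycle is then $\{|z_1|=|z_2|\}$, and the invariants recover the partition.
\end{proof}

\section{ECH capacities are not sharp, and ball packing is hard}

\subsection{Branching domains}

\begin{lemma}\label{lem:estimates}
Let $\mathbf a$ be a finite or infinite list, with $V=\frac12\sum a_j^2$ and $P=\frac12\sum a_j<\infty$. Then
\[
2\sqrt{kV}-3P\le c_k(\mathbf a)\le2\sqrt{kV}.
\]
If all the $a_j$ are equal, then $c_k(\mathbf a)^2+2Pc_k(\mathbf a)\le4kV$.
\end{lemma}

\begin{proof}
Both upper bounds follow from (F1) and the Cauchy--Schwarz inequality. For the lower bound with $k\ge1$, let $t=\sqrt{V/k}$ and $d_j=\max(0,\lfloor a_j/t-\frac12\rfloor)$. Then $\sum d_j(d_j+1)\le2V/t^2=2k$, and $\sum d_ja_j\ge2V/t-3P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:notsharp}]
\emph{Step 1.} Suppose that $\Omega$ branches. Let $w_1,\ldots,w_n$ be the weights removed up to and including the first stage at which both pieces are nonempty. Call these two pieces $\Theta^-$ and $\Theta^+$. Let $V^\pm$ be their areas, and let $V=V^-+V^+$. Let $\mathbf s$ be the list of $N$ equal numbers $s=\sqrt{2V/N}$. We claim that for large $N$,
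\begin{equation}\label{eqn:allowed}
c_k(\mathbf s)\le c_k(X_{\Theta^-}\sqcup X_{\Theta^+})\qquad\text{for all }k.
\end{equation}

By (F2) and Lemma~\ref{lem:estimates}, there are constants $C,c_0>0$ such that for $k\ge1$ the right side is at least $\max(c_0,2\sqrt{kV}-C)$. Suppose that $c=c_k(\mathbf s)$ is larger than this, and put $P=Ns/2$. Then
\[
c^2+2Pc\le4kV<(c+C)^2,
\]
so $P<C+C^2/2c_0$. But $P=\sqrt{NV/2}$ tends to infinity with $N$. This proves \eqref{eqn:allowed}.

By (F1), (F2) and \eqref{eqn:allowed}, the list $(w_1,\ldots,w_n,\mathbf s)$ satisfies all the ECH inequalities for $X_\Omega$. Suppose that it packs $X_\Omega$. Apply Proposition~\ref{prop:split} $n$ times. At each of the first $n-1$ stages one piece is empty, so all remaining balls pass to the other. At the last stage we find $N=N^-+N^+$ such that $N^\pm$ copies of $s$ fit $\Theta^\pm$.

Letting $k\to\infty$ in Lemma~\ref{lem:estimates} gives $N^\pm s^2/2\le V^\pm$. Both inequalities must be equalities, so $NV^-/V$ is an integer. Since $0<V^-/V<1$, this fails for at least one of any two consecutive values of $N$. So ECH capacities are not sharp.

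\emph{Step 2.} For ellipsoids, sharpness is (F5). Suppose that the upper boundary of $\Omega$ is $C^1$ and is not a line segment. Then its normal directions fill a nontrivial interval, and the decomposition does not terminate. We show that $\Omega$ branches.

If it does not, then each stage discards at most a line segment of the upper boundary. So the arc that remains still has all of these normal directions. On the other hand, its normals lie in the cone spanned by two lattice vectors of determinant one. Initially these vectors are $(1,0)$ and $(0,1)$, and each stage replaces one of them by their sum. The angle of this cone tends to zero, which is a contradiction.
\end{proof}

\subsection{Bin packing}

Let $\Pi_n$ be the concave lattice polygon whose upper boundary starts at $(0,3n)$ and has the edge vectors
\[
(1,-2),\ (1,-1),\ (3,-2),\ (2,-1),\ \ldots,\ (2n-1,-2),\ (n,-1),
\]
and let $\Pi_0=\emptyset$. The polygon in Theorem~\ref{thm:np} is $\Pi_2$.

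\begin{proposition}\label{prop:bins}
The list $(2,5,\ldots,3n-1,a_1,\ldots,a_r)$ packs $X_{\Pi_n}$ if and only if $(a_1,\ldots,a_r)$ can be divided into $n$ sublists, each of which packs $B(1)$.
\end{proposition}

\begin{proof}
The second edge of $\Pi_n$ lies on the line $x+y=3n-1$, so $w=3n-1$ and $\Pi_n^-=\Delta(1)$. The change of coordinates that defines $\Pi_n^+$ acts on edge vectors by $(\xi,\eta)\mapsto(\xi+\eta,\eta)$, so $\Pi_n^+=\Pi_{n-1}$. Thus the weights of $\Pi_n$ are $2,5,\ldots,3n-1$ and $n$ copies of $1$. By (F4) the condition is sufficient.

For necessity, apply Proposition~\ref{prop:split} $n$ times. A ball of size at least $2$ does not fit $\Delta(1)$, so at each stage the remaining large balls pass to the next polygon. A sublist which fits $\Delta(1)$ packs $B(1)$, by (F5).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:np}]
The bin packing problem asks whether positive integers $n_1,\ldots,n_r\le M$ can be divided into $n$ sets, each with sum at most $M$. It is NP-complete in the strong sense, and it is NP-complete for $n=2$ \cite{gj}.

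By \cite{mp,biran}, a list with all $a_j\le1/3$ packs $B(1)$ if and only if $\sum a_j^2\le1$. Indeed, the only other constraints are inequalities $\sum m_ja_j\le d$ with $m_j\ge0$ and $\sum m_j=3d-1$.

Given an instance of bin packing, consider the $R=r+9n$ numbers $V_j$ consisting of the $n_j/(19M)$ and $9n$ copies of $2/19$. They are multiples of $1/(19M)$. A set of them with sum at most $1$ contains at most nine copies of $2/19$. Hence they can be divided into $n$ sets with sums at most $1$ exactly when the instance is solvable.

Choose positive rational numbers $a_j$ with
\[
V_j-\frac1{19MR}<a_j^2\le V_j.
\]
This can be done with a common denominator that is polynomial in $M$ and $R$. Then $a_j<1/3$, and for any set $S$ of indices, $\sum_Sa_j^2\le1$ if and only if $\sum_SV_j\le1$. By Proposition~\ref{prop:bins}, the instance is solvable if and only if $(2,5,\ldots,3n-1,a_1,\ldots,a_R)$ packs $X_{\Pi_n}$.
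\end{proof}

\subsection{Convex bodies near the ball}

\begin{proof}[Proof of Theorem~\ref{thm:convexbodies}]
Since $\sigma_m\to0$, the domains $X_m$ converge smoothly to the ball, and so are strictly convex for large $m$. Also $X_m=X_\Omega$, where $\Omega$ is bounded by the curve $x+y=1+\sigma_m(x-y)^4$. This region is concave and symmetric, with $w=1$. Its intercept $b$ satisfies $b=1+\sigma_mb^4$. Put
\[
\delta=\frac1{4m},\qquad a_0=1-\delta.
\]
As $125/729<1/4$, we have $\Omega\subset\Delta(1+\delta)$ for large $m$.

For real $k\ge0$ let $G(k)=\ell_\Omega(k+1,k)-k$. This is a concave function with $G(0)=0$. Writing $d=x-y$, we find
\[
G(k)=\frac12+\min_{|d|\le b}\Big(\big(k+\tfrac12\big)\sigma_md^4+\frac d2\Big).
\]
For large $m$ and $k\ge m-1$ the minimum is attained in the interior, and
\begin{equation}\label{eqn:G}
G(k)=\frac12-\frac{27}{80}\Big(\frac{m+1/2}{k+1/2}\Big)^{1/3}.
\end{equation}
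In particular $G(m)=13/80$, and $G$ is strictly concave on $[m-1,\infty)$.

Write $a_j=\delta+g_j$ for $j\ge1$. In all the lists below, $\sum_{j\ge1}a_j=33/40+O(1/m)$, so Theorem~\ref{thm:exact} applies. It says that the list packs $X_m$ if and only if there is a partition such that
\begin{equation}\label{eqn:Gcriterion}
\sum_{j\in S}g_j\le G(|S|)\qquad\text{whenever }S\subset I^-\text{ or }S\subset I^+.
\end{equation}
Let $\bar g_k=G(k)/k$. This sequence is nonincreasing, and $\bar g_{m-1}>\bar g_m>\bar g_{m+1}$.

(a) Take $m$ of the $g_j$ equal to $\bar g_m$, and $m+1$ of them equal to $\bar g_{m+1}$. This list satisfies \eqref{eqn:Gcriterion}, and so does every list obtained by permuting the $g_j$. The average of these lists has $2m+1$ equal values $g_j>\bar g_{m+1}$. In any partition one side contains $m+1$ of them, which violates \eqref{eqn:Gcriterion}.

(b) The partition problem asks whether given nonnegative integers with total $2M>0$ have a subset with sum $M$. It is NP-complete \cite{gj}. By appending zeros, we may assume that there are $2m$ integers $n_j$, with $m$ large, and that the subset is required to have exactly $m$ elements.

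By \eqref{eqn:G} we have $m(G(m)-G(m-1))\to9/80$. So for large $m$,
\[
\bar g_{m-1}-\bar g_m=\frac{G(m)-m(G(m)-G(m-1))}{m(m-1)}\ge\frac1{40m^2}.
\]
Define rational numbers
\[
g_j=\bar g_m+\frac{n_j-M/m}{80m^2M},\qquad j=1,\ldots,2m.
\]
Then $0<g_j\le\bar g_{m-1}$ and $\sum g_j=2G(m)$.

Suppose that \eqref{eqn:Gcriterion} holds with $|I^-|=k$. Then $2G(m)\le G(k)+G(2m-k)$. By strict concavity near $m$, this forces $k=m$ and $\sum_{I^-}g_j=G(m)$. The last equation says that $\sum_{I^-}n_j=M$.

Conversely, suppose that $|I^-|=m$ and $\sum_{I^-}n_j=M$. Then \eqref{eqn:Gcriterion} holds with equality for $S=I^\pm$. It holds for smaller sets $S$ because $g_j\le\bar g_{m-1}\le\bar g_{|S|}$. So the list packs $X_m$ if and only if the partition problem has a solution.
\end{proof}

\end{document}
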